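\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Ell}{\operatorname{Ell}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbf H}
\newcommand{\tG}{\widetilde G}
\newcommand{\bF}{\breve F}
\newcommand{\bO}{\breve O}
\newcommand{\bA}{\breve{\mathbb A}}
\newcommand{\kb}{\bar k}
\newcommand{\ii}{\mathsf i}
\newcommand{\jj}{\mathsf j}
\newcommand{\pp}{\mathsf p}
\newcommand{\sct}{\mathsf s}
\newcommand{\qq}{\mathfrak q}
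\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Metaplectic cusp eigenforms]{Metaplectic Cusp Eigenforms and the Twisted Hall Algebra of a Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an everywhere unramified Shimura correspondence over function fields for covers of every Dynkin type and every degree. Let $\tG$ be a Brylinski--Deligne cover of a split group and let $H$ be the split group with the same dual group. Suppose that $G$ and the dual group have simply connected derived groups, that the characteristic exceeds twice the Coxeter number, and that the constant field has enough roots of unity. Then $\tG$ and $H$ have the same automorphic systems of Hecke eigenvalues, and those which are not Eisenstein occur in the two spaces of cusp forms with the same multiplicity. For $\GL_n$, in any characteristic, we deduce that the twisted Hall algebra of vector bundles is isomorphic to the ordinary one.
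\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} Let $X$ be a smooth projective curve over a finite field $k$. Its unramified automorphic forms for the groups $\GL_n$ make up the Hall algebra of vector bundles, in which the cusp eigenforms play the role of simple roots \cite{Kap}. The structure of this algebra rests on two questions: which systems of Hecke eigenvalues are carried by cusp forms, and how many times does each one occur? The Langlands correspondence \cite{LLa} and the multiplicity one theorem answer them. Starting from these answers and from \cite{BS}, Fratila \cite{Fr} wrote down all the cusp eigenforms of an elliptic curve and factored its Hall algebra.

We study the same two questions on any curve, for groups of any type, and in the presence of a twist.

\subsection{} Let $G$ be a split reductive group. An invariant quadratic form $Q$ on its cocharacters gives a line bundle on the stack of $G$-bundles, of which the determinant of cohomology is the basic example. Given a character $\chi$ of $k^\times$ of order $N$, one can replace functions on $G$-bundles by functions on the punctured line bundle which transform by $\chi$. These are the unramified genuine automorphic forms on a metaplectic cover $\tG$.

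The local Hecke algebras of $\tG$ are those of another split group $H$, which depends on $Q$ and $N$. The Langlands program for covers \cite{GL,We,GG} leads one to expect a global relation between the automorphic forms of $\tG$ and those of $H$. Its prototype is Shimura's correspondence between modular forms of half-integral and of integral weight.

\subsection{} Here is what is known in the literature. Over number fields, Flicker \cite{Fl1} treated the covers of $\GL_2$. For covers of $\GL_n$ there are the results of Flicker and Kazhdan \cite{FK}, under local hypotheses which exclude unramified forms, and those of Mezo \cite{Me}, under a condition on the degree. For the double cover of $\Sp_{2n}$ one has the theta correspondence, used by Waldspurger and by Gan and Ichino \cite{GI}, and Li's theory of endoscopy \cite{Li}. Already the cubic cover of $\SL_3$ is the object of a separate program \cite{FO}.

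Over function fields, V.~Lafforgue \cite[\S14]{VLa} and Zhao \cite{Zh} attach Galois parameters to genuine cusp forms on any cover. Their results neither produce genuine cusp forms nor count them.

\subsection{} We now state our results. Precise definitions are given in Sections \ref{S:not} and \ref{S:Hecke}. A system $c$ of Hecke eigenvalues is called \emph{Eisenstein} if it comes from a cusp eigenform on a proper Levi subgroup.

\begin{thm}[see Theorem \ref{T:main}]\label{T:intro}
Suppose that $G$ has simply connected derived group and that $H$ has connected centre. Suppose that $\operatorname{char}k$ exceeds twice the Coxeter number and that $2N|W|$ divides $|k^\times|$, where $W$ is the Weyl group.
\begin{enumerate}
\item $\tG$ and $H$ have the same Eisenstein systems.
\item Every other system has the same multiplicity in the unramified cusp forms on $\tG$ and in those on $H$.
\end{enumerate}
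\end{thm}

The theorem applies to the covers of $G_2$, $F_4$ and $E_8$ of every degree. It applies to every simply connected group when $N$ is divisible enough, and then $H$ is the Langlands dual group of $G$. After the centre of $G$ has been enlarged it applies to every type and every degree (Remark \ref{R:scope}). It says nothing on ramified forms, nor on the number of cusp forms whose eigenvalues are Eisenstein. For the standard cover of $\GL_n$ there are no such cusp forms, and the result is complete in every characteristic.

\begin{thm}[see Theorem \ref{T:Hall}]
Suppose that $\chi(-1)=1$. The unramified genuine cusp eigenforms of rank $n$ correspond bijectively to the ordinary ones, and the twisted Hall algebra of vector bundles on $X$ is isomorphic to the ordinary one.
\end{thm}

For an elliptic curve this extends the tensor decomposition of \cite{Fr} to the twisted algebra.

\subsection{} The proof compares two trace formulas. Their elliptic terms are attached to maximal tori $T$. We show that for $\tG$ they are indexed by a group of pairs $(\gamma,\psi)\in T\times T^\vee$, where $T^\vee$ is the dual torus \emph{over the function field}. The exact sequence
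\[
1\to T_H\to T\times T^\vee\to T_H^\vee\to 1
\]
turns such a pair into a conjugacy class of $H$ and an endoscopic character. Ng\^o's fundamental lemmas \cite{Ngo} then match the terms one by one. With base points on Steinberg's section no transfer factor has to be defined.

Several tools are borrowed. The regular test functions are Flicker's \cite{Fl2}. The use of Hecke operators to remove the continuous spectrum comes from \cite{LV,BLZZ}. The descent of a metaplectic orbital integral to an endoscopic one appears in \cite{FK,Li} for the groups treated there. The normalization at a regular element is Kottwitz's \cite{Ko3}, and the computation over $\kb$ is modelled on \cite{Ngo}.

\subsection{} Sections \ref{S:not} and \ref{S:Hecke} introduce the covers, their Hecke operators and the twisted Hall algebra. Section \ref{S:main} contains the statements. In Section \ref{S:ell} we expand the elliptic terms, and in Section \ref{S:loc} we compute their local factors. The proofs are assembled in Section \ref{S:proofs}. Three lemmas are left to the Appendix.

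\section{Notations and metaplectic groups}\label{S:not}

\subsection{} Let $k=\mathbb F_q$ have characteristic $p$ and let $X$ be smooth, projective and geometrically connected over $k$, of genus $g_X$. We write $F,\A,\mathbb O$ for its function field, ad\`eles and integral ad\`eles, and $F_v,O_v,\varpi_v,q_v$ for the usual objects at a place $v$.

The corresponding objects for $X\otimes\kb$ are $\bF$, $\bA$ and, for $x\in X(\kb)$, the completions $\bF_x\supset\bO_x$. We put $\bF_v=\prod_{x|v}\bF_x$. The Frobenius $\sigma$ fixes $F$ and acts on $\kb$ by $a\mapsto a^q$. The tame symbol $(a,b)\in\kb^\times$ on $\bF_x$ is normalized so that $(a,b)=b(x)^{\val a}$ when $b$ is a unit. On $\bF_v$ and on id\`eles we take the product of the local symbols.

Throughout, $\chi$ is a character of $k^\times$ of order $N$ with $\chi(-1)=1$, and $e=(q-1)/N$. We choose an embedding $\eta:\kb^\times\to\C^\times$ such that $\chi(a)=\eta(a^e)$. This formula extends $\chi$ to $\kb^\times$.

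\subsection{} Let $G$ be a split reductive group over $k$ with simply connected derived group. Let $SU$ be a Borel subgroup, $Y$ the cocharacter lattice of $S$, $Y^*$ its dual, and $W$ the Weyl group. Let $Q:Y\to\Z$ be a $W$-invariant quadratic form and $B:Y\to Y^*$ its bilinear form, so that $B\alpha^\vee=Q(\alpha^\vee)\alpha$.

Brylinski and Deligne \cite{BD} attach to $Q$ an extension of $G$ by $K_2$. The tame symbol turns it into central extensions of $G(\bF_x)$, $G(\bF_v)$ and $G(\bA)$ by $\kb^\times$. The fixed points of $\sigma$ in the last two are extensions $\tG(F_v)$ and $\tG(\A)$ by $k^\times$. There are canonical splittings over $G(\bO_x)$, over $G(\bF)$, and over unipotent radicals. The last ones are compatible with the others and with conjugation.

Choose a basis $y_1,\dots,y_n$ of $Y$ containing the simple coroots $y_j=\alpha_j^\vee$, $j\in\Delta$. Order it so that each simple coroot either precedes, or follows, all the other basis vectors which are not $B$-orthogonal to it. To achieve this, colour the Dynkin diagram with two colours and put one colour first and the other last. There are lifts $\tilde y_j(a)$ of $y_j(a)$ with
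\begin{equation}\label{E:rel}
\tilde y_j(a)\tilde y_j(b)=(a,b)^{Q(y_j)}\tilde y_j(ab),\qquad
[\tilde y_i(a),\tilde y_j(b)]=(a,b)^{B(y_i,y_j)}.
\end{equation}
For $j\in\Delta$ they are $\tilde y_j(a)=w_j(a)w_j(1)^{-1}$, where $w_j(a)=x_j(a)x_{-j}(-a^{-1})x_j(a)$ is a product of lifted root elements. For $t=\prod y_j(t_j)$ put $\sct(t)=\tilde y_1(t_1)\cdots\tilde y_n(t_n)$. This is the canonical lift when $t$ is rational or integral.

\subsection{} Write $Q(\alpha^\vee)/N=b_\alpha/n_\alpha$ in lowest terms, with $n_\alpha>0$. The split group $H$ has cocharacter lattice, roots and coroots
\[
Y_H=\{y\in Y: By\in NY^*\},\qquad \alpha_H=\alpha/n_\alpha,\qquad \alpha_H^\vee=n_\alpha\alpha^\vee .
\]
Its Weyl group is $W$ and its dual group is the dual group of $\tG$ \cite{Mc,We}. Let $S_H,S^\vee,S_H^\vee$ be the split tori over $k$ with cocharacter lattices $Y_H,Y^*,Y_H^*$. The inclusion $Y_H\subset Y$ and the map $B/N$ define
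\[
\ii:S_H\to S,\qquad \jj:S_H\to S^\vee .
\]

Fix a central extension $H_1\to H$ by a split torus $S_0$ such that $H_1$ has simply connected derived group. Put $A=Y_H/\sum\Z\alpha_H^\vee$. For a field or local ring $\mathsf R$ over $k$, lifting to $H_1$ and abelianizing gives a homomorphism $\partial:H(\mathsf R)\to A\otimes\mathsf R^\times$. It is constant on strongly regular stable classes.

\subsection{} Consider the pull-back of $\tG(\A)$ to $S_H(\A)$ by $\ii$. A unitary character $\epsilon$ of this group is \emph{distinguished} if it is $\chi^{-1}$ on $k^\times$ and is trivial on $S_H(F)$, on $S_H(\mathbb O)$, and on the lifts $\tilde y_j(a^{n_{\alpha_j}})$ of the simple coroots of $H$ (compare \cite{GG}). By Lemma \ref{L:dist} such characters exist and have the form
\[
\epsilon(\delta,\sct(\ii\delta))=\qq(\partial\delta),\qquad \qq=\prod_v\qq_v ,
\]
where the function $\qq$ equals $1$ on rational and on integral points. We fix one.

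\section{Hecke operators and the twisted Hall algebra}\label{S:Hecke}

\subsection{} For each of our groups, $K_v$ is the group of $O_v$-points, of volume $1$, and $I_v$ is the Iwahori subgroup. We put $K=\prod K_v$. Automorphic forms on $\tG$ transform under $k^\times$ by $\chi$, and test functions by $\chi^{-1}$. We write $1_{K_v}$ also for the unit of the spherical Hecke algebra of $\tG(F_v)$.

Let $\lambda\in Y_H$ be dominant and put $\ell(\lambda)=\sum_{\alpha>0}\alpha(\lambda)$. Let $\tilde\theta_\lambda$ be the bi-$I_v$-invariant test function supported over $I_v\lambda(\varpi_v)I_v$ such that
\begin{equation}\label{E:theta}
\tilde\theta_\lambda(\sct(\ii\delta))=q_v^{-\ell(\lambda)/2}\vol(I_v)^{-1}\qq_v(\partial\delta)
\qquad\text{for }\delta\in\lambda(\varpi_v)S_H(O_v).
\end{equation}
The function $\theta_\lambda$ on $H(F_v)$ is defined in the same way, with the roots of $H$ and without $\qq_v$.

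\begin{thm}[\cite{Sa,Mc,GG}]
The Iwahori--Hecke algebras of $H(F_v)$ and $\tG(F_v)$ are isomorphic, by a map which sends $\theta_\lambda$ to $\tilde\theta_\lambda$ and $1_{K_v}$ to $1_{K_v}$.
\end{thm}

As usual $\lambda\mapsto\theta_\lambda$ extends to an embedding of $\C[Y_H]$. The centre is $\C[Y_H]^W$, and multiplication by $1_{K_v}$ identifies it with the spherical Hecke algebra. Put
\[
P_v=\prod_{\alpha>0}\bigl(1-q_v\theta_{\alpha_H^\vee}\bigr)^{|W|}.
\]

\begin{lemma}\label{L:Kato}
Suppose that $H$ has connected centre.
\begin{enumerate}
\item $P_v$ kills every module of dimension at most $|W|$ which is killed by $1_{K_v}$.
\item The trace of $P_v\theta_\lambda$ on the simple spherical module with parameter $z\in\Hom(Y_H,\C^\times)$ is $\sum_{w\in W}P_v(wz)\,(wz)(\lambda)$. This function of $\lambda$ is not identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The stabilizer of $z$ in $W$ is generated by the reflections with $z(\alpha_H^\vee)=1$. So by \cite[Theorem 2.4]{Kat} the module induced from $z$ is generated by its spherical vector if $P_v(z)\neq0$. Hence every eigenvalue $z$ of $\C[Y_H]$ on a module killed by $1_{K_v}$ is a zero of $P_v$, which gives (1). By (1), the trace in (2) is the trace on the whole principal series. Finally $P_v(wz)\ne0$ if $|(wz)(\alpha_H^\vee)|\geq1$ for all $\alpha>0$.
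\end{proof}

\subsection{} The algebra $\TT=\bigotimes_v\C[Y_H]^W$ acts on the unramified automorphic forms of $\tG$ and of $H$. A \emph{system} is a character $c$ of $\TT$, that is, a family $(c_v)$ of semisimple classes in the dual group. We denote by $\mult_{\tG}(c)$ the dimension of the space of cuspidal genuine functions on $G(F)\backslash\tG(\A)/K$ with eigenvalue $c$, and define $\mult_H(c)$ likewise.

A standard Levi subgroup $M$ of $G$ inherits the cover, the ordered basis and $\epsilon$. The group attached to it is the corresponding Levi subgroup of $H$.

\begin{defin}
A system is \emph{Eisenstein} for $\tG$ (resp.\ $H$) if it is the image of the system of an unramified cusp eigenform on a proper standard Levi subgroup.
\end{defin}

We use freely the reduction theory and the pseudo-Eisenstein series of \cite[Chapters I, II]{MW}, which is written for covers.

\subsection{}\label{ss:Hall} Take $G=\GL_n$ with the cover obtained by restriction from $\Sp_{2n}$, so that $Q$ is the sum of the squares of the coordinates. Diagonal blocks commute in this cover, each carries the cover of its own rank, and permutation matrices exchange them; see \cite{Kpl}. With $N'=N/\gcd(2,N)$ we have $H=\GL_n$ and $\ii(\delta)=\delta^{N'}$. For $\epsilon$ we take the $n$-th tensor power of a distinguished character for $\GL_1$.

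Let $\widetilde\HH_X$ be the direct sum over $n\ge0$ of the spaces of finitely supported genuine functions on $\GL_n(F)\backslash\widetilde{\GL}_n(\A)/K$. The product of $\varphi$ and $\varphi'$, of ranks $n$ and $n'$, is $q^{(1-g_X)nn'/2}$ times the unitarily normalized pseudo-Eisenstein series of $\varphi\otimes\varphi'$. We call $\widetilde\HH_X$ the \emph{twisted Hall algebra}. For the trivial cover this is the Hall algebra $\HH_X^{\mathrm{vec}}$ of vector bundles, with the order of factors of \cite{Kap}.

Let $\varphi_i,\varphi_i'\in\widetilde\HH_X$ be cuspidal of ranks $n_i,n_i'$. The scalar product formula \cite[II.2.1]{MW} and the Gindikin--Karpelevich formula \cite{Mc,Gao} give
\begin{equation}\label{E:Gram}
(\varphi_1\cdots\varphi_r,\varphi_1'\cdots\varphi'_{r'})=\sum_w\bigl(\mathsf L_w(\varphi_1\otimes\dots\otimes\varphi_r),\ \varphi'_{w(1)}\otimes\dots\otimes\varphi'_{w(r)}\bigr).
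\end{equation}
Here $w$ runs over the bijections with $n'_{w(i)}=n_i$, and
\[
\mathsf L_w=\prod_{i<j,\ w(i)>w(j)}q^{(1-g_X)n_in_j}\prod_v
\frac{\det(1-q_v^{-1}c_{i,v}\otimes c_{j,v}^{-1})}{\det(1-c_{i,v}\otimes c_{j,v}^{-1})}
\]
is expanded as a series of Hecke operators, of which finitely many contribute. Note that $\mathsf L_w$ does not depend on $\chi$.

\section{The main results}\label{S:main}

Let $h$ be the largest Coxeter number of a simple factor of $G$. Our hypotheses, which pass to Levi subgroups, are:
\begin{itemize}
\item[(H1)] the centre of $H$ is connected;
\item[(H2)] $p>2h$, and $2N|W|$ divides $q-1$.
\end{itemize}

\begin{thm}\label{T:main}
Assume \textup{(H1)} and \textup{(H2)}, and let $c$ be a system.
\begin{enumerate}
\item $c$ is Eisenstein for $\tG$ if and only if it is Eisenstein for $H$.
\item If $c$ is not Eisenstein, then $\mult_{\tG}(c)=\mult_H(c)$.
\end{enumerate}
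\end{thm}

\begin{rem}\label{R:scope}
Let $G$ be simple and simply connected, with $Q=1$ on short coroots. If $NY^*\subset BY$, then $\jj$ identifies $H$ with the Langlands dual of $G$, and (H1) holds. This covers $\SL_n$ for $n\mid N$, the groups $\Sp_{2n}$ and $E_7$ for $2\mid N$, the group $E_6$ for $3\mid N$, and spin groups for $4\mid N$. For $G_2,F_4,E_8$, (H1) always holds.

For arbitrary $N$, replace $G$ by $G\rtimes S_{\mathrm{ad}}$ and extend $Q$ to the invariant form which vanishes on the cocharacters of $S_{\mathrm{ad}}$. If $\omega_j$ are the fundamental coweights of $S_{\mathrm{ad}}$, the vectors $n_{\alpha_j}\omega_j$ lie in $Y_H$ and are dual to the simple roots of $H$. So (H1) holds.
\end{rem}

\begin{thm}\label{T:Hall}
Consider the covers of Subsection \ref{ss:Hall}, with no hypothesis other than $\chi(-1)=1$.
\begin{enumerate}
\item For every $n$ and every system $c$ we have $\mult_{\widetilde{\GL}_n}(c)=\mult_{\GL_n}(c)$. Thus the lines of genuine cusp eigenforms correspond bijectively to the irreducible $\ell$-adic Weil local systems of rank $n$ on $X$.
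\item There is an isomorphism of algebras $\HH_X^{\mathrm{vec}}\simeq\widetilde\HH_X$ which preserves the rank, the scalar product and the action of the Hecke operators.
\end{enumerate}
\end{thm}

Together with the main theorems of \cite{Fr}, this gives the following.

\begin{cor}
Let $X$ be an elliptic curve and $X_n=X\otimes\mathbb F_{q^n}$. The genuine cusp eigenforms of rank $n$ are indexed by the Galois orbits of length $n$ of characters of $\Pic(X_n)$. The algebra $\widetilde\HH_X$ is a restricted tensor product, with one factor for each $n$ and each orbit of length $n$ of characters of $\Pic^0(X_n)$. Up to reversing the product, this factor is the subalgebra generated by the $t_{(1,d)}$, $d\in\Z$, in the algebra $\boldsymbol{\mathcal E}^n_{\sigma,\bar\sigma}$ of \cite{Fr}.
\end{cor}

\section{The elliptic terms}\label{S:ell}

In this section and the next we assume (H1) and (H2).

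\subsection{} Fix a place $o$ of degree $d$ prime to $p$. Put $\Lambda=Y_H^W$ and $\Xi=\{y(\varpi_o):y\in\Lambda\}$, a central subgroup of $G(\A)$ and of $H(\A)$. Let $\Sigma\ni o$ be a finite set of places and let $\lambda_v\in Y_H$, $v\in\Sigma$, be strictly dominant. The associated \emph{regular functions} are
\[
\tilde f=\bigotimes_{v\in\Sigma}\tilde\theta_{\lambda_v}\otimes\bigotimes_{v\notin\Sigma}1_{K_v},\qquad
f=\bigotimes_{v\in\Sigma}\theta_{\lambda_v}\otimes\bigotimes_{v\notin\Sigma}1_{K_v}.
\]
By the Iwahori factorization, every element of $I_v\lambda_v(\varpi_v)I_v$ is $I_v$-conjugate to an element of $\lambda_v(\varpi_v)S(O_v)$; see \cite{Fl2}. So a rational element with a conjugate in the support of $\tilde f$ or $f$ is strongly regular. Put
\[
\Ell(\tilde f)=\int_{G(F)\Xi\backslash G(\A)}\ \sum_{\gamma\in G(F)\text{ elliptic}}\tilde f(g^{-1}\gamma g)\,dg,
\]
and define $\Ell(f)$ likewise. The integrands have compact support. Our aim is the equality $\Ell(\tilde f)=\Ell(f)$.

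\subsection{} Let $\rho:\operatorname{Gal}(F^{\mathrm{sep}}/F)\to W$ be a continuous homomorphism with image $\Gamma$. Twisting the split tori by $\rho$ gives tori $T,T^\vee,T_H,T_H^\vee$ over $F$. We say that $\rho$ is elliptic if $Y^\Gamma=Y^W$.

For each $v$ choose a place of $F^{\mathrm{sep}}$ above it. This determines a point $x\mid v$, the image $\Gamma_x\subset W$ of inertia, and a reduction $\bar t\in S(\kb)$ for each $t\in T(\bF_x)$ which is bounded. Call $\gamma\in T(F)$, or $\delta\in T_H(F)$, \emph{relevant} if it is bounded outside $\Sigma$ and has valuation in $W\lambda_v$ at each $v\in\Sigma$. The tori then split at the places of $\Sigma$. Only relevant elements contribute to $\Ell$.

The fields $\bF$ and $\bF_x$ are $C_1$. So the points of a torus over a finite Galois extension of either one form a cohomologically trivial module, and in particular the norm is surjective. Over a splitting field $\breve E$ of $T$, the tame symbol and the duality between $Y$ and $Y^*$ pair $T$ with $T^\vee$. The rule $\la\Nm t',\psi\ra=\la t',\psi\ra_{\breve E}$ therefore defines a pairing
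\[
\la\ ,\ \ra:T(\bF_x)\times T^\vee(\bF_x)\to\kb^\times .
\]
We extend it to $\bF_v$ and $\bA$ by taking products. By Weil reciprocity it is trivial on $T(\bF)\times T^\vee(\bF)$. If $\psi$ is bounded, then $\la t,\psi\ra=\bar\psi(\val t)$, where $\val:T(\bF_x)\to Y_{\Gamma_x}$ is the homomorphism of \cite[\S7]{Ko2}. Finally
\[
\la\sigma t,\psi\ra=\la t,\psi^*\ra,\qquad\text{where }\psi^*=\sigma^{-1}(\psi)^q .
\]
A solution $\psi\in T^\vee(\bF)$ of $\psi^*=\psi$ has finite order, so it is constant. These solutions form the group $S^\vee(\kb)^\Gamma=\Hom(Y_\Gamma,\kb^\times)$.

\begin{defin}
A pair $(\gamma,\psi)\in T(F)\times T^\vee(\bF)$ is \emph{admissible} if $\psi^*\psi^{-1}=(B\gamma)^e$.
\end{defin}

The map $(\ii,\jj):Y_H\to Y\oplus Y^*$ has a saturated image, which is Lagrangian for the standard symplectic form. Hence there is an exact sequence of tori
\[
1\to T_H\xrightarrow{(\ii,\jj)}T\times T^\vee\xrightarrow{\ \pp\ }T_H^\vee\to1,
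\qquad \pp(\gamma,\psi)=\ii^\vee(\psi)\,\jj^\vee(\gamma)^{-1},
\]
where $\ii^\vee$ and $\jj^\vee$ are the transposes. Since $\ii^\vee B=N\jj^\vee$, the image $\kappa$ of an admissible pair satisfies $\kappa^*=\kappa$, so it lies in $S_H^\vee(\kb)^\Gamma$. At a place where the elements are bounded, put
\begin{align*}
R_v(\gamma,\psi)&=\{\alpha:\alpha(\bar\gamma)=\alpha^\vee(\bar\psi)=1\},\\
R_v(\delta,\kappa)&=\{\alpha:\alpha_H(\bar\delta)=\alpha_H^\vee(\kappa)=1\}.
\end{align*}

\begin{prop}\label{P:pairs}
Let $\kappa\in S_H^\vee(\kb)^\Gamma$. There are $z\in S(k)^\Gamma$ with $z^e=1$ and $\zeta\in S^\vee(\kb)^\Gamma$ such that
\[
\delta\longmapsto(\gamma,\psi)=(z\,\ii\delta,\ \zeta\,\jj\delta)
\]
is a bijection from $T_H(F)$ onto the set of admissible pairs above $\kappa$, and such that $R_v(\gamma,\psi)=R_v(\delta,\kappa)$ wherever $\delta$ is bounded.
\end{prop}

\begin{proof}
For each root we have
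\begin{equation}\label{E:roots}
\begin{gathered}
\alpha(\ii\delta)=\alpha_H(\delta)^{n_\alpha},\qquad \alpha^\vee(\jj\delta)=\alpha_H(\delta)^{b_\alpha},\\
\alpha_H^\vee(\pp(\gamma,\psi))=\alpha^\vee(\psi)^{n_\alpha}\alpha(\gamma)^{-b_\alpha}.
\end{gathered}
\end{equation}
Let $R_\kappa=\{\alpha:\alpha_H^\vee(\kappa)=1\}$, and let $(z,\zeta)\in S(\kb)\times S^\vee(\kb)$ be any point above $\kappa$. As $n_\alpha$ and $b_\alpha$ are coprime, for $\alpha\in R_\kappa$ the pair $(\alpha(z),\alpha^\vee(\zeta))$ has the form $(a^{n_\alpha},a^{b_\alpha})$. A basis of $R_\kappa$ is linearly independent, so after multiplying by a point of $S_H(\kb)$ we get
\begin{equation}\label{E:central}
\alpha(z)=\alpha^\vee(\zeta)=1\qquad\text{for all }\alpha\in R_\kappa .
\end{equation}

The group $\bigcap_{R_\kappa}\ker\alpha$ is the product of a torus $S'$ and a finite group. The order of the latter divides the index of connection of $R_\kappa$, hence $|W|$. Moreover $\pp(S'\times1)$ lies in $(\bigcap\ker\alpha_H^\vee)^0=\ii^\vee((\bigcap\ker\alpha^\vee)^0)$. So we may also arrange that $z^{|W|}=1$. By (H2), $z\in S(k)$ and $z^e=1$.

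By (H1) the stabilizer of $\kappa$ in $W$ is $W(R_\kappa)$. Hence $\Gamma$ fixes $(z,\zeta)$, and this pair is admissible. The admissible pairs form a group. For $\delta\in T_H(\bF)$ with $\ii\delta$ rational, admissibility of $(\ii\delta,\jj\delta)$ says that $\sigma^{-1}(\jj\delta)^q=(\jj\delta)^q$. This holds exactly when $\jj\delta$, hence $\delta$, is rational. We have obtained the bijection.

By \eqref{E:roots}, $R_v(\gamma,\psi)\subset R_\kappa$. The last assertion now follows from \eqref{E:roots} and \eqref{E:central}.
\end{proof}

\subsection{} We next choose a base point in each stable class. Put $\st(a)=g_1\cdots g_n$, where $g_j=x_j(a_j)w_j(1)$ for $j\in\Delta$, and $g_j=y_j(a_j)$ with $a_j$ invertible for $j\notin\Delta$. Let $\nu$ be the same product with $a_j=0$ for $j\in\Delta$. It represents a Coxeter element $\mathsf c$. We use two facts \cite{St,HeL}:
\begin{itemize}
\item[(S1)] the $\st(a)$ are regular and form a section of $G\to S/W$;
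\item[(S2)] over any field, each element of $U\nu U$ is $U$-conjugate to some $\st(a)$.
\end{itemize}
They pass from semisimple groups to $G$ by arguing in each fibre over $G/G_{\mathrm{der}}$.

We identify a strongly regular $\gamma\in T(F)$ with the element $\st(a)\in G(F)$ which has the same image in $S/W$, and $T$ with its centralizer. Lifting each factor $g_j$ gives a lift $\tilde\gamma$ at each place, and the product of these is the rational lift. If $\gamma$ is bounded at $v$, then by (S1) it lies in $K_v$ and has regular reduction, and $\tilde\gamma$ is its canonical lift.

For a strongly regular $\delta\in T_H(F)$ we choose a lift $\delta_1$ to the twisted torus $T_1$ of $H_1$, by Hilbert 90. We take its base point in $H_1(F)$ and project it to $H(F)$. For both groups, the strongly regular stable classes thus correspond to the $W$-orbits of pairs consisting of $\rho$ and a strongly regular rational point. These orbits are free.

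\begin{lemma}\label{L:baseH}
Let $\delta$ be bounded at $v$ and put $R=\{\alpha:\alpha_H(\bar\delta)=1\}$. If $\Gamma_x\subset W(R)$, the base point of $\delta$ is $H(F_v)$-conjugate to an element of $K_v$ with regular reduction. Otherwise its stable class does not meet $K_v$.
\end{lemma}

\begin{proof}
If $\delta\in K_v$, then $T_H$ is a maximal torus in the connected centralizer of the prime-to-$p$ part of $\delta$. This group is split over $\bF_x$ and has root system $R$, so $\Gamma_x\subset W(R)$.

Conversely, suppose that $\Gamma_x\subset W(R)$. Then $\Gamma_x$ fixes every lift of $\bar\delta$ to the split torus of $H_1$. The pro-$p$ part of $\delta$ also has a fixed bounded lift, since $p\nmid|W|$. So $\delta$ has a bounded lift in $T_1(\bF_x)$, and $s_0\delta_1$ is bounded for some $s_0\in S_0(F_v)$.

The centre of $H_1$ is connected, so $1-\mathsf c$ maps its cocharacter lattice onto the coroot lattice. Therefore $s_0\st(a)$ is conjugate to some $\st(a')$ by an $F_v$-point of the split torus. By (S1), $\st(a')$ is integral with regular reduction.
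\end{proof}

\begin{lemma}\label{L:comm}
Let $\gamma\in G(O_v)$ be strongly regular with centralizer $T$ and topological Jordan decomposition $su$. Let $L$ be the connected centralizer of $s$, and let tildes denote canonical lifts.
\begin{enumerate}
\item If $g\in G(\bF_x)$ and $g^{-1}ug$ is integral, then $g^{-1}\tilde ug$ is its canonical lift.
\item The image of $L_{\mathrm{sc}}(\bF_x)$ commutes with $\tilde s$.
\item For $t\in T(\bF_x)$ we have $t\tilde\gamma t^{-1}=\la t,B\gamma\ra\tilde\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The two splittings over $G(\bO_x)\cap gG(\bO_x)g^{-1}$ differ by a character with values in $\kb^\times$. By the Cartan decomposition we may take $g=y(\varpi_v)$. The character is then trivial on root subgroups and on $S(1+\varpi_v\bO_x)$, hence on a congruence subgroup. Since $u^{p^a}\to1$, it is trivial on $u$.

(2) The commutator with $\tilde s$ is a character of $L(\bF_x)$, and $L_{\mathrm{sc}}(\bF_x)$ is perfect.

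(3) After conjugating by $G(\bO_x)$ we have $s\in S(\kb)$. Then $L(\bF_x)$ is generated by $S(\bF_x)$ and $L_{\mathrm{sc}}(\bF_x)$. By \eqref{E:rel}, the character in (2) is the composite of $Bs$ with Kottwitz's homomorphism $L(\bF_x)\to\pi_1(L)$. Restrict it to $T$ and use (1).
\end{proof}

When $T$ is split, (3) holds for every $\gamma$ by \eqref{E:rel}. So it holds at all places for a relevant $\gamma$.

\subsection{} Give volume $1$ to the parahoric subgroup of $T(F_v)$. This fixes a measure on each $G(F_v)$-orbit in $(T\backslash G)(F_v)$. A point of this variety is represented by some $g\in G(\bF_v)$ with $g\sigma(g)^{-1}\in T(\bF_v)$. Extend $\tilde f_v$ to $\kb^\times\tG(F_v)$ by means of $\chi^{-1}$. For $(\gamma,\psi)$ admissible with $\gamma$ relevant, put
\begin{equation}\label{E:O}
\mathcal O_v(\gamma,\psi)=|D(\gamma)|_v^{1/2}\int_{(T\backslash G)(F_v)}\eta\la g\sigma(g)^{-1},\psi\ra\ \tilde f_v(g^{-1}\tilde\gamma g)\,dg ,
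\end{equation}
where $D$ is the Weyl discriminant. Replacing $g$ by $tg$ multiplies the two factors of the integrand by $\eta\la t,\psi/\psi^*\ra$ and $\eta\la t,B\gamma\ra^e$. These cancel, so the integral is well defined. The same formula on $H$, without a cover, defines the usual $\kappa$-orbital integral $\mathcal O_v(\delta,\kappa)$.

For elliptic $\rho$, let $\mathfrak K_\rho$ be the finite group of the $\kappa\in S_H^\vee(\kb)^\Gamma$ which are trivial on $d\Lambda$.

\begin{prop}\label{P:expansion}
There are constants $C_\rho$ such that
\[
\Ell(\tilde f)=\sum_{\rho}C_\rho\sum_{(\gamma,\psi)}\prod_v\mathcal O_v(\gamma,\psi),\qquad
\Ell(f)=\sum_{\rho}C_\rho\sum_{(\delta,\kappa)}\prod_v\mathcal O_v(\delta,\kappa).
\]
Here $\rho$ is elliptic, $\gamma$ and $\delta$ are relevant, $(\gamma,\psi)$ is admissible, and $\pp(\gamma,\psi)$ and $\kappa$ lie in $\mathfrak K_\rho$.
\end{prop}

\begin{proof}
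Since $H^1(\bF,T)=1$, each class in $H^1(F,T)$ is given by its value $\tau\in T(\bF)$ on $\sigma$. Put $G_\tau=\{g\in G(\bA):g\sigma(g)^{-1}=\tau\}$. By the Hasse principle for split groups, $G_\tau$ is nonempty exactly when $\tau$ comes from a rational element stably conjugate to $\gamma$. In that case $G_\tau=g_0G(\A)$ with $g_0\in G(\bF)$. The cover splits over $G(\bF)$, so the stable class of $\gamma$ contributes
\[
\Ell_\gamma=\sum_{\tau\in H^1(F,T)}\int_{T(F)\Xi\backslash G_\tau}\tilde f(g^{-1}\tilde\gamma g)\,dg .
\]

Let $t\in T(\bA)$ be such that $t\sigma(t)^{-1}\in T(\bF)$. For suitable $a$ the element $t\sigma^a(t)^{-1}$ is bounded everywhere, hence of finite order. So $t\sigma(t)^{-1}$ defines a class in $H^1(F,T)$, and the substitution $g\mapsto tg$ gives $\Ell_\gamma=\chi\la t,B\gamma\ra\Ell_\gamma$. By Lemma \ref{L:psi}, $\Ell_\gamma$ vanishes unless $\gamma$ belongs to an admissible pair.

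Suppose that it does. The $\psi$ occurring with $\gamma$ in the statement form a torsor under $\Hom(Y_\Gamma/d\Lambda,\kb^\times)$. The group $Y_\Gamma/d\Lambda$ is finite of order prime to $p$, and the torsion of $Y_\Gamma$ embeds in it. By reciprocity we may insert $\eta\la\tau,\psi\ra=1$ and $|D(\gamma)|=1$ in the term of $\tau$. That term becomes $\vol(T(F)\Xi\backslash T(\A))$ times a product of integrals \eqref{E:O}, each taken over the orbit given by the local class of $\tau$.

By Tate--Nakayama duality the sequence
\[
H^1(F,T)\to\bigoplus_vH^1(F_v,T)\xrightarrow{\ \sum\val\ }(Y_\Gamma)_{\mathrm{tors}}
\]
is exact. Let $\ker^1(T)$ be the kernel of the first map. Fourier inversion on $Y_\Gamma/d\Lambda$ gives
\[
\Ell_\gamma=\frac{\vol(T(F)\Xi\backslash T(\A))\,|\ker^1(T)|}{|Y_\Gamma/d\Lambda|}\sum_\psi\prod_v\mathcal O_v(\gamma,\psi).
\]
The same computation applies to $H$.

By the formula of Ono and Oesterl\'e \cite{Oe}, the fraction is the ratio of our measure on $T(\A)$ to the Tamagawa measure, up to a power of $\log q$ which depends only on the rank of $\Lambda$. This ratio is the same for $T$ and $T_H$. Indeed $\ii$ is an isogeny of degree prime to $p$, so it identifies the Artin $L$-functions and the Lie algebras of the N\'eron models, and the connected special fibres have the same number of points. We take $C_\rho$ to be the fraction divided by $|W|$.
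\end{proof}

\section{Some local computations}\label{S:loc}

Let $(\gamma,\psi)$ and $(\delta,\kappa)$ correspond as in Proposition \ref{P:pairs}. Then $\gamma$ is relevant if and only if $\delta$ is, and we assume that they are.

\subsection{} We begin with the places of $\Sigma$.

\begin{lemma}\label{L:hyp}
For $v\in\Sigma$ we have $\mathcal O_v(\delta,\kappa)=1$ and $\mathcal O_v(\gamma,\psi)=\qq_v(\partial\delta)$.
\end{lemma}

\begin{proof}
The tori are split, so these are ordinary orbital integrals. After applying an element of $W$ we view $\delta$ in $\lambda_v(\varpi_v)S_H(O_v)$. Put $t=z\,\ii\delta=\prod y_j(t_j)$. We compute modulo $\ker\chi$.

We claim that $\tilde\gamma$ is conjugate to $\sct(t)$. Put $b_j=\tilde y_j(t_j)x_{-j}(-t_j)$ for $j\in\Delta$ and $b_j=\tilde y_j(t_j)$ otherwise, and let $b=b_1\cdots b_n$. Then $b\in\sct(t)U^-$, so $b$ is conjugate to $\sct(t)$ because $t$ is regular. For $j\in\Delta$ we have
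\[
b_j=x_j(-t_j)\,\tilde y_j(t_j)\,\tilde y_j(t_j^{-1})\,w_j(1)\,x_j(-t_j^{-1}),
\]
and $\tilde y_j(t_j)\tilde y_j(t_j^{-1})=\pm1$ lies in $\ker\chi$. Since lengths add in the product $\mathsf c$, we get $b\in U\tilde\nu U$. Here $\tilde\nu$ is the lift of $\nu$ with $a_j=t_j$ for $j\notin\Delta$. These coordinates are values of characters of $G$, so $\tilde\gamma$ also lies in $U\tilde\nu U$. This set projects injectively to $G(F_v)$. By (S2) and (S1), $b$ and $\tilde\gamma$ are therefore $U(F_v)$-conjugate, which proves the claim.

If $g^{-1}tg\in I_v\lambda_v(\varpi_v)I_v$, then $g^{-1}tg$ is $I_v$-conjugate into $tS(O_v)$, and hence $g\in S(F_v)I_v$. As $|D(t)|_v=q_v^{\ell(\lambda_v)}$, the integral equals $q_v^{\ell(\lambda_v)/2}\vol(I_v)\tilde\theta_{\lambda_v}(\sct(t))$. Finally $z$ is an $N$-th power in $S(k)$, so $\sct(t)=\sct(z)\sct(\ii\delta)$. Now apply \eqref{E:theta}. For $H$ only this last paragraph is needed.
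\end{proof}

\subsection{} Let $M$ be a reductive group over $O_v$ and let $Z\in\mathfrak m(F_v)$ be regular semisimple and topologically nilpotent. Write $SO(M,Z)$ for the stable orbital integral of the characteristic function of $\mathfrak m(O_v)$, multiplied by $|D(Z)|_v^{1/2}$. With our measures, and for $p$ prime to the order of the Weyl group, it depends only on the adjoint group and on the image of $Z$ in its Lie algebra.

\begin{thm}[{Ng\^o \cite[Th\'eor\`emes 1 et 2]{Ngo}}]\label{T:Ngo}
Assume that $p$ exceeds twice the Coxeter numbers involved.
\begin{enumerate}
\item Let $L$ be semisimple and simply connected over $O_v$. Let $Z\in\mathfrak l(O_v)$ be as above, with regular reduction and centralizer $T'$. Let $\varkappa$ be a Galois invariant character of finite order of $X_*(T')$, and put $R=\{\alpha:\varkappa(\alpha^\vee)=1\}$. The normalized $\varkappa$-orbital integral of the characteristic function of $\mathfrak l(O_v)$, with base point $Z$, vanishes unless inertia acts through $W(R)$. In that case it equals $SO(M,Z)$, where $M\supset T'$ is the unramified group with root system $R$.
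\item $SO(M,Z)$ is unchanged by an isogeny of root data which is invertible over $\Z_{(p)}$.
\end{enumerate}
\end{thm}

Ng\^o takes his base point on the Kostant section. An element $Z$ as in (1) is $L_{\mathrm{ad}}(O_v)$-conjugate to that point, so the integral is the same. The vanishing in (1) is the usual one for ramified endoscopic data; see \cite[7.5]{Ko1} and \cite[\S\S3.9, 8.2]{Ngo}.

To pass to Lie algebras we fix quasi-logarithms $\Phi_G:G\to\mathfrak g$ and $\Phi_H:H\to\mathfrak h$ over $k$. These are equivariant morphisms which send $1$ to $0$ and whose differential there is the identity. They exist because $p>2h$. They restrict to quasi-logarithms on connected centralizers of semisimple elements. They map topologically unipotent elements bijectively onto topologically nilpotent ones, preserving integrality, regularity of the reduction and $|D|_v$; see \cite[\S1.8]{KV}.

\begin{prop}\label{P:unit}
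For $v\notin\Sigma$ we have $\mathcal O_v(\gamma,\psi)=\mathcal O_v(\delta,\kappa)$.
\end{prop}

\begin{proof}
Put $R=R_v(\gamma,\psi)=R_v(\delta,\kappa)$. Write $\gamma=su$ and let $L$ be as in Lemma \ref{L:comm}.

Suppose that $g^{-1}\gamma g$ is integral. Then $s$ and $g^{-1}sg$ are $G(\bO_x)$-conjugate to points of $S(\kb)$ in one $W$-orbit, so $g\in L(\bF_x)G(\bO_x)$. Thus the support of the integrand in \eqref{E:O} lies over $(L\backslash G)(O_v)$. By Lang's theorem this set is one $K_v$-orbit, and it has volume $1$. So we may replace $G$ by $L$ in \eqref{E:O}.

Now $T\backslash L=T_{\mathrm{sc}}\backslash L_{\mathrm{sc}}$, so we may take $g$ in $L_{\mathrm{sc}}(\bF_v)$. By Lemma \ref{L:comm}, $\tilde f_v(g^{-1}\tilde\gamma g)$ is then $1$ if $g^{-1}ug$ is integral and $0$ otherwise. The other factor is $\eta\bar\psi(\val(g\sigma(g)^{-1}))$. Let $\varkappa$ be the restriction of $\eta\bar\psi$ to the coroot lattice of $L$. It is Galois invariant, by admissibility and because $Bs$ is trivial on that lattice.

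Hence $\mathcal O_v(\gamma,\psi)$ is the normalized $\varkappa$-orbital integral on the Lie algebra of $L_{\mathrm{sc}}$, taken at the projection of $\Phi_G(u)$. This base point has regular reduction because $\gamma$ has. By Theorem \ref{T:Ngo}(1),
\[
\mathcal O_v(\gamma,\psi)=\begin{cases}SO(M,\Phi_G(u))&\text{if }\Gamma_x\subset W(R),\\0&\text{otherwise,}\end{cases}
\]
where $M\supset T$ is unramified with root system $R$.

By Lemma \ref{L:baseH} the same argument applies to $H$. It gives $SO(M_H,\Phi_H(u_H))$ or $0$, under the same conditions. Here $u_H$ is the pro-$p$ part of $\delta$, so that $u=\ii(u_H)$, and $M_H\supset T_H$ has roots $\alpha_H$, $\alpha\in R$. By Theorem \ref{T:Ngo}(2),
\[
SO(M_H,\Phi_H(u_H))=SO(M,d\ii\,\Phi_H(u_H)).
\]
The elements $\Phi_G(\ii u_H)$ and $d\ii\,\Phi_H(u_H)$ differ by a $W$-equivariant automorphism of the formal completion of $\operatorname{Lie}S$ at $0$. Lemma \ref{L:log} finishes the proof.
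\end{proof}

\section{Proofs of the main results}\label{S:proofs}

\subsection{} There are six steps. The first three prove Theorem \ref{T:main} and the others prove Theorem \ref{T:Hall}.

\smallskip
Step 1: $\Ell(\tilde f)=\Ell(f)$ for all regular functions.

Step 2: if $c$ is Eisenstein for neither group, its two multiplicities agree.

Step 3: the two groups have the same Eisenstein systems.

Step 4: for $\GL_n$ the hypothesis (H2) is not needed.

Step 5: a genuine cusp eigenform on $\GL_n$ never has an Eisenstein system.

Step 6: the two Hall algebras are isomorphic.

\subsection{Proof of Step 1} Propositions \ref{P:pairs} and \ref{P:expansion} put the terms on the two sides in bijection. By Lemma \ref{L:hyp} and Proposition \ref{P:unit},
\[
\prod_v\mathcal O_v(\gamma,\psi)=\prod_{v\in\Sigma}\qq_v(\partial\delta)\prod_v\mathcal O_v(\delta,\kappa).
\]
If the last product is nonzero, the stable class of $\delta$ meets $K_v$ for each $v\notin\Sigma$, so $\qq_v(\partial\delta)=1$ at these places. The product over $\Sigma$ is then $\qq(\partial\delta)=1$. \qed

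\subsection{Proof of Step 2} Let $\omega$ be the character of $\Lambda$ defined by $c_o$. After twisting by a positive real character we may assume that it is unitary. On each group we consider the $L^2$-space of automorphic functions on which the central translations $\theta_y$, $y\in\Lambda$, at $o$ act by $\omega$.

The unramified cusp eigenforms of a Levi subgroup fall into finitely many families under unramified twisting. Each family is parametrized by a complex torus, and the map $c'\mapsto c'_o$ is a finite morphism on this torus. So the Eisenstein systems of the two groups form a Zariski closed set of characters of $\TT$, which does not contain $c$. Only finitely many cuspidal systems induce $\omega$. Hence there is $\mathsf h\in\TT$ with $\mathsf h(c)=1$ which vanishes, for both groups, on all Eisenstein systems and on all other cuspidal systems inducing $\omega$.

Let $\Sigma\ni o$ contain the places occurring in $\mathsf h$, and put
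\[
\phi=\mathsf h\prod_{v\in\Sigma}P_v\theta_{\lambda_v}\ \otimes\ \bigotimes_{v\notin\Sigma}1_{K_v},
\]
where $\mathsf h$ is viewed in the centre of the Iwahori--Hecke algebra at $\Sigma$. This is a test function on either group. If the $\lambda_v$ are dominant enough, it is a linear combination of regular functions, with the same coefficients on both sides.

Consider a representation induced from an irreducible cuspidal representation $\pi$ of a Levi subgroup, possibly the whole group. If $\pi$ is ramified outside $\Sigma$, then $\phi$ kills it. If $\pi$ is ramified at $v\in\Sigma$, the induced representation has no $K_v$-invariants, and its $I_v$-invariants have dimension at most $|W|$. So $\phi$ kills it by Lemma \ref{L:Kato}. If $\pi$ is unramified, $\mathsf h$ acts by its value on the system of $\pi$.

It follows that $\phi$ kills all pseudo-Eisenstein series from proper parabolic subgroups, hence the orthogonal complement of the cusp forms. It is an operator of finite rank, with trace
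\begin{equation}\label{E:trace}
\mult(c)\prod_{v\in\Sigma}\ \sum_{w\in W}P_v(wc_v)\,(wc_v)(\lambda_v).
\end{equation}
Each factor of the product is a nonzero combination of characters of $Y_H$, so it does not vanish identically on any translate of the dominant cone. Choose the $\lambda_v$ dominant enough and such that all factors are nonzero. The trace is also the integral of the kernel over the diagonal:
\begin{equation}\label{E:kernel}
\int_{G(F)\Xi\backslash G(\A)}\ \sum_{y\in\Lambda}\omega(y)^{-1}\sum_{\gamma\in G(F)}(\theta_y\phi)(g^{-1}\gamma g)\,dg ,
\end{equation}
and likewise for $H$. By the product formula only finitely many $y$ contribute.

It remains to remove the non-elliptic elements. For each subgroup $\Gamma\subset W$ with $Y^\Gamma\ne Y^W$, choose a nonzero $\Gamma$-invariant $\xi_\Gamma\in Y^*$ which vanishes on $Y^W$. If an element whose torus has Galois group $\Gamma$ contributes to \eqref{E:kernel}, the product formula for its image under $\xi_\Gamma$ gives
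\[
\sum_{v\in\Sigma}\deg v\cdot\xi_\Gamma(w_v\lambda'_v)=0 .
\]
Here $w_v\in W$, and $(\lambda_v')$ belongs to one of the regular functions making up $\phi$.

Choose a dominant $\mu\in Y_H$ with $\xi_\Gamma(w\mu)\neq0$ for all $\Gamma$ and $w$, and replace $\lambda_o$ by $\lambda_o+a\mu$. For large $a$ the above relation is impossible. The factor at $o$ in \eqref{E:trace} is an exponential sum in $a$ which is nonzero at $a=0$, so it is nonzero for some large $a$. For this $a$, Step 1 shows that \eqref{E:kernel} has the same value for the two groups. Then \eqref{E:trace} gives $\mult_{\tG}(c)=\mult_H(c)$. \qed

\subsection{Proof of Step 3} We use induction on the semisimple rank. For a torus there are no Eisenstein systems. In general, Theorem \ref{T:main} for a proper Levi subgroup shows that a system which is cuspidal for one of its two groups is cuspidal or Eisenstein for the other. So $\tG$ and $H$ have the same Eisenstein systems. With Step 2, this proves Theorem \ref{T:main}. \qed

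\subsection{Proof of Step 4} Steps 2 and 3 use (H2) only through Step 1. Lemma \ref{L:comm}, and Lemma \ref{L:hyp} with $z=1$, do not use it. We prove Step 1 for $\GL_n$ directly, by the reduction to automorphic induction used in \cite{FK}.

Let $\gamma$ be relevant and elliptic, and put $E=F[\gamma]$. By Lemma \ref{L:comm}, $\chi$ of the commutator with $\tilde\gamma$ on $\A_E^\times$ is the square of the $N$-th Hilbert symbol with $\gamma$. So $\gamma$ contributes only if $\gamma=\delta^{N'}$ with $\delta\in E^\times$. There are then $N'$ roots $\delta$, which are pairwise non-conjugate. On the other hand $\Xi$ is generated by $\varpi_o^{N'}$ in $G$ and by $\varpi_o$ in $H$, so the volume attached to $\gamma$ is $N'$ times that attached to $\delta$. As in Step 1, it remains to compare the normalized orbital integrals of $1_{K_v}$ for $v\notin\Sigma$.

Write $\delta=su$ and descend, as in Proposition \ref{P:unit}, to the centralizer of $s^{N'}$. It is a product of groups $\GL_a(F_1)$ with $F_1/F_v$ unramified. On one factor, let $F_2/F_1$ be the unramified extension generated by an $N'$-th root of $s^{N'}$, and let $b$ be its degree. By Lemma \ref{L:comm}, we obtain the orbital integral of the unit twisted by $\varkappa\circ\det$, where $\varkappa$ is an unramified character of order $b$.

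The fundamental lemma for automorphic induction holds in every positive characteristic \cite{HL}. It says that this normalized integral, computed from a base lattice stable under the integers $O_2$ of $F_2$, is $\varkappa(\varpi_v)^r$ times the normalized orbital integral of the unit of $\GL_{a/b}(F_2)$. Here $r$ is the length of $O_2[\gamma]/O_1[\gamma]$ over the integers $O_1$ of $F_1$, and $\varkappa(\varpi_v)^r=\pm1$. Our base lattice is $O_1[\gamma]$, because $\gamma$ has regular reduction, and this cancels the sign.

We can embed $F_2$ so that the centralizer of $s$ is a Levi subgroup of $\GL_{a/b}(F_2)$. Moreover $u$ and $u^{N'}$ stabilize the same lattices. Parabolic descent now gives the normalized orbital integral of $\delta$. \qed

\subsection{Proof of Step 5} The positivity argument below is of the kind used for quivers in \cite{SV}.

Grade $\TT$ so that an operator of degree $j$ shifts the degrees of functions on $H$ by $j$. It shifts the degrees of genuine functions by $N'j$. Let $\varphi=\sum\varphi_m$ be a genuine cusp eigenform, decomposed by degree, with system $c$ and unitary central character. Then $\bar c_v=c_v^{-1}$. For $\mathsf h$ of degree $j$ we have $\mathsf h\varphi_m=\mathsf h(c)\varphi_{m+N'j}$. The adjoint of $\mathsf h$ has eigenvalue $\overline{\mathsf h(c)}$, so
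\begin{equation}\label{E:norm}
\|\varphi_{m+N'j}\|=\|\varphi_m\|\qquad\text{if }\mathsf h(c)\ne0 .
\end{equation}

Let $\varphi'$ be another such form, with system $c'$, and suppose that their ranks $n$ and $n'$ differ. Put
\[
L(c,c',t)=\prod_v\det(1-t^{\deg v}c_v\otimes c_v'^{-1})^{-1},\qquad \frac{L(c,c',t)}{L(c,c',t/q)}=\sum_ja_jt^j .
\]
By \eqref{E:Gram}, the norm of a product of a component of $\varphi$ and a component of $\varphi'$ is the product of their norms. Apply the Cauchy--Schwarz inequality to $\varphi_m\varphi'_{m'}$ and $\varphi'_{m'-N'j}\varphi_{m+N'j}$. By \eqref{E:Gram} and \eqref{E:norm} it gives $|a_j|\le q^{(g_X-1)nn'}$. Hence $L(c,c',t)$ converges for $|t|<1$.

Suppose now that $c$ is Eisenstein. Then $c_v=\bigoplus_iq_v^{r_i}c_{i,v}$, with $r_i$ real and $c_i$ unitary cuspidal systems of smaller rank. Put $r=\max|r_i|$. By the above, $L(c,c,t)$ converges for $|t|<q^{-r}$.

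By Cauchy's identity its Euler factor at $v$ is $\sum_\lambda|s_\lambda(c_v)|^2t^{|\lambda|\deg v}$, where the $s_\lambda$ are the Schur functions. All coefficients are nonnegative. The terms $\lambda=(1^n)$ show that the radius of convergence is at most $q^{-1/n}$, so $r>0$. But $c_v$ has an eigenvalue of modulus at least $q_v^r$, so a single Euler factor has radius at most $q^{-2r}$. This is a contradiction.

The same argument applies to the trivial cover. So both multiplicities vanish for Eisenstein systems. Theorem \ref{T:Hall}(1) follows from Step 4, the multiplicity one theorem for $\GL_n$, and \cite{LLa}. \qed

\subsection{Proof of Step 6} We first compare the cuspidal parts. They are spanned by the components $\varphi_m$ of unitary cusp eigenforms. Systems which are not twists of each other differ on the degree zero part of $\TT$, so they give orthogonal subspaces.

For a given $c$, the degrees of the homogeneous $\mathsf h$ with $\mathsf h(c)\neq0$ form a group $l\Z$. The restriction of $\varphi$ to one class of degrees modulo $N'l$ is again an eigenform. By multiplicity one, $\varphi$ is supported on a single class. By \eqref{E:norm}, after scaling, its components form an orthonormal family $(\mathsf e_i)_{i\in\Z}$, with $\mathsf h\,\mathsf e_i=\mathsf h(c)\,\mathsf e_{i+j/l}$ for $\mathsf h$ of degree $j$. This description does not involve $\chi$. By Theorem \ref{T:Hall}(1), there is thus an isometric $\TT$-linear isomorphism $\iota$ between the cuspidal parts in each rank.

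Both algebras are generated by their cuspidal parts. Indeed, in a given rank and degree, all but finitely many bundles split as $\mathcal E'\oplus\mathcal E''$ with nonzero summands and $\Hom(\mathcal E',\mathcal E'')=\operatorname{Ext}^1(\mathcal E'',\mathcal E')=0$. A function supported on such a bundle is a product. So the span of the products contains all functions vanishing on a certain finite set. Its orthogonal, which is the cuspidal part, is therefore a complement to it.

By \eqref{E:Gram}, the monomials $\varphi_1\cdots\varphi_r$ and $\iota(\varphi_1)\cdots\iota(\varphi_r)$ have the same Gram matrices. Both scalar products are positive definite, so these monomials satisfy the same linear relations. Hence $\iota$ extends to an isometric isomorphism of algebras. It commutes with the Hecke operators, because these act on a product through their restriction to the Levi subgroup. \qed

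\appendix
\section{}

\begin{lemma}\label{L:dist}
Distinguished characters exist. For each of them, $\epsilon(\delta,\sct(\ii\delta))$ is a product of local functions of $\partial\delta$.
\end{lemma}

\begin{proof}
By \eqref{E:rel}, the cocycle of $\sct$ is bimultiplicative and takes the value $(a,b)^{\beta(y,y')}$ on $(y(a),y'(b))$. Here $\beta(y_i,y_j)$ is $B(y_i,y_j)$, $Q(y_j)$ or $0$ according as $i>j$, $i=j$ or $i<j$. By our choice of order, for $j\in\Delta$ one of the linear forms $\beta(y_j,\cdot)$ and $\beta(\cdot,y_j)$ is divisible by $Q(y_j)$. Also $\beta$ is skew-symmetric modulo $N$ on $Y_H$. Hence $\beta$ modulo $N$ descends from $Y_H$ to $A$.

After pushing out by $\chi$, our group is therefore the pull-back of a commutative extension of $A\otimes\A^\times$. The characters trivial on the lifted simple coroots are those which factor through this extension. The section $\sct$ is multiplicative on the rational points, by reciprocity, and on the integral points. So the subgroup generated by these two lifted subgroups meets the roots of unity trivially. The required character of the roots of unity then extends to the quotient by this subgroup. The cocycle is trivial on elements at different places, which gives the factorization.
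\end{proof}

\begin{lemma}\label{L:psi}
Let $\gamma\in T(F)$ and $\mathcal C=T(\bA)/T(\bF)$. If $\la t,B\gamma\ra^e=1$ for all $t\in\mathcal C^\sigma$, then $\gamma$ belongs to an admissible pair.
\end{lemma}

\begin{proof}
Since $\kb^\times$ is divisible, there is a homomorphism $\vartheta:\mathcal C\to\kb^\times$ with $\vartheta(\sigma(t)/t)=\la t,B\gamma\ra^e$. Let $E/F$ be a finite Galois splitting field of $T$, with constant field $\mathbb F_{q^a}$ and Frobenius $\sigma_E$. Let $\mathcal C_E$ be the analogue of $\mathcal C$ over $\breve E$, and put $\vartheta_E=\vartheta\circ\Nm$. Iterating the equation for $\vartheta$ gives
\[
\vartheta_E(\sigma_E(t)/t)=\la t,B\gamma\ra_{\breve E}^{(q^a-1)/N},\qquad t\in\mathcal C_E .
\]
Taking $t\in T(\A_E)$, we see that the coordinates of $B\gamma$ have trivial $N$-th Hilbert symbol with every id\`ele of $E$. Hence $B\gamma=\psi_1^N$ with $\psi_1\in T^\vee(E)$.

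The characters $\vartheta_E$ and $\la\cdot,\psi_1\ra_{\breve E}$ now agree on $(\sigma_E-1)\mathcal C_E$. By Lang's theorem this is the kernel of the degree map $\mathcal C_E\to Y$. So $\vartheta_E=\la\cdot,\psi\ra_{\breve E}$, where $\psi$ is $\psi_1$ times a constant.

An element $\psi$ is determined by the character it defines, and $\vartheta_E$ is invariant under $\operatorname{Gal}(\breve E/\bF)$. So $\psi\in T^\vee(\bF)$. The norm is surjective, so $\vartheta=\la\cdot,\psi\ra$. The equation for $\vartheta$ then reads $\psi^*\psi^{-1}=(B\gamma)^e$.
\end{proof}

\begin{lemma}\label{L:log}
Let $M\supset T$ and $R$ be as in Proposition \ref{P:unit}. Let $Z,Z'\in\mathfrak t(F_v)$ be regular and topologically nilpotent. Suppose that $Z'=\Psi(Z)$ for a $W(R)$-equivariant automorphism $\Psi$ of the formal completion of $\operatorname{Lie}S$ at $0$. Then $SO(M,Z)=SO(M,Z')$.
\end{lemma}

\begin{proof}
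Let $p_i$ be basic invariants of $\mathfrak m$ over $\kb$. Their gradients for a nondegenerate invariant form are equivariant polynomial maps $\mathfrak m\to\mathfrak m$. Since $p\nmid|W|$, Solomon's theorem \cite{So} gives $\Psi=\sum a_i\nabla p_i$, where the $a_i$ are power series in the $p_j$. Thus $Z'=\sum a_i(Z)\nabla p_i(Z)$ with $a_i(Z)\in\bO_x$.

So every $g\in M(\bF_x)$ which conjugates $Z$ into $\mathfrak m(\bO_x)$ does the same to $Z'$. The converse follows by using $\Psi^{-1}$. Finally $\Psi$ preserves each reflection hyperplane, so $|D(Z)|_v=|D(Z')|_v$.
\end{proof}

\end{document}
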